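\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\RR{{\mathbb R}}
\def\MM{{\mathbb M}}
\def\BB{{\mathbb B}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\C{{\cal C}}
\def\H{{\cal H}}
\def\K{{\cal K}}
\def\L{{\cal L}}
\def\P{{\cal P}}
\def\R{{\cal R}}
\def\V{{\cal V}}
\def\Ad{{\rm Ad}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\title{\bf Conformal Covariance and the Absence of Sectors with Infinite Statistical Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in three or more space-time dimensions, every irreducible conformally covariant representation with positive energy of a conformal net of von Neumann algebras has finite statistical dimension. For a Haag dual conformal net on four dimensional Minkowski space, every covariant representation with positive energy is a direct sum of DHR sectors with finite statistics.
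\end{abstract}

\section{Introduction}

Doplicher, Haag and Roberts \cite{DHR} attached to every superselection sector a statistical dimension, which is a positive integer or infinite. Longo \cite{Lon89} identified it with the square root of the index of a subfactor. The sectors of finite dimension have conjugates and form the dual of a compact gauge group \cite{DR}. The sectors of infinite dimension are left out of this picture, and it is an old problem to decide when they can be ruled out, see \cite{Dop}.

The main positive result is due to Fredenhagen \cite{Fre81}, see also \cite{BF}: a sector containing a massive particle, with an isolated mass shell, has finite statistics. This gives no information on conformal theories, which have no such shells. On the circle, in fact, infinite dimension does occur. After the examples of Fredenhagen \cite{Fre94} and the arguments of Rehren \cite{Reh}, Carpi \cite{Car03} proved that the Virasoro net with $c=1$ has a continuum of irreducible sectors with infinite dimension, all M\"obius covariant with positive energy. More examples are in \cite{Car04,LX}. The introduction of \cite{Car03} points out that it was not known whether such sectors can be excluded in four dimensions for reasonable algebras of observables.

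In this note we answer this question for conformal field theory. We prove (Theorem \ref{main}) that in $n\geq 3$ space-time dimensions {\it every irreducible conformally covariant representation with positive energy of a conformal net has finite dimension}. Nothing is assumed beyond the axioms of a conformal net: we use neither the split property, nor a phase space condition, nor a stress-energy tensor, nor charged fields. For Haag dual nets in four dimensions it follows that every covariant representation with positive energy is a direct sum of sectors with finite statistics (Corollary \ref{dhr}). Thus there is no continuous superselection structure, and the compact gauge group of \cite{DR} accounts for all these representations.

The proof does not use permutation symmetry or fusion rules. It rests on the fact that for $n\geq 3$ a light cone has a non amenable symmetry group. Following Longo \cite{Lon97} and Bertozzini, Conti and Longo \cite{BCL}, we attach to the representation a weight $\psi$ on the commutant of a light cone algebra, and we have to show that $\psi$ is bounded. We construct a decreasing family of subalgebras which are invariant under a free group $\Gamma$ of Lorentz transformations and whose intersection is trivial. This produces almost $\Gamma$-invariant vectors in the GNS space of $\psi$. The argument behind Kazhdan's relative property (T), see \cite{BHV}, then gives a translation invariant vector, and this forces $\psi$ to be bounded.

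The triviality of the intersection comes from an additivity property of the vacuum representation (Proposition \ref{dense}), which we show to be automatic. To prove it we use commuting generators of half-sided modular inclusions. They are an abstract version of those introduced for cuts of a null surface by Casini, Teste and Torroba \cite{CTT}, from whom this idea is taken.

Conformal covariance, of the net and of the representation, is essential for our argument. We make no claim about theories or sectors which are only Poincar\'e covariant.

\section{Conformal nets, their representations and weights}

Let $\MM$ be Minkowski space of dimension $n\geq 3$, with standard basis $e_0,\dots,e_{n-1}$, product $a\cdot b$ of signature $(+,-,\dots,-)$ and open light cones $V_\pm$. We regard $\MM$ as the set of points spacelike to a point $i^0$ of the cylinder $\widetilde\MM=\RR\times S^{n-1}$, on which the universal covering group $G$ of ${\rm SO}_0(2,n)$ acts. Let $\K$ be the $G$-orbit of a double cone. It contains the bounded double cones of $\MM$, for which we reserve the letter $O$, and the cones $V_-+a$. If $X\in\K$, then the interior $X^c$ of its spacelike complement in $\widetilde\MM$ is also in $\K$. Each $X\in\K$ is preserved by a one-parameter subgroup $\Lambda_X$ of $G$, where $\Lambda_{V_-}(t)$ is the dilation by $e^{2\pi t}$, $\Lambda_{gX}(t)=g\Lambda_X(t)g^{-1}$ and $\Lambda_{X^c}(t)=\Lambda_X(-t)$.

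A {\it conformal net} is a family $\A=\{\A(X)\,|\,X\in\K\}$ of von Neumann algebras on a separable Hilbert space $\H$, $\dim\H>1$, with the following properties.
\begin{itemize}
\item[(i)] {\it Isotony and locality.} $\A(X)\subset\A(Y)$ if $X\subset Y$, and $\A(X^c)\subset\A(X)'$.
\item[(ii)] {\it Covariance.} There is a continuous unitary representation $U$ of $G$ on $\H$ such that $U(g)\A(X)U(g)^*=\A(gX)$.
\item[(iii)] {\it Positivity of the energy.} The translations $U(a)=e^{ia\cdot P}$ have spectrum in $\overline{V}_+$.
\item[(iv)] {\it Vacuum.} There is a $U$-invariant unit vector $\Omega$, unique up to a phase, and it is cyclic for $\bigvee_O\A(O)$.
\end{itemize}
Every conformally covariant local net on $\MM$ extends to the cylinder in this way \cite{BGL}. The following consequences are standard, see \cite{BGL}.
\begin{itemize}
\item[(v)] $\Omega$ is cyclic and separating for each $\A(X)$, and $\A(X)$ is a type III factor.
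\item[(vi)] The modular unitaries of $(\A(X),\Omega)$ are $U(\Lambda_X(t))$, and $\A(X)'=\A(X^c)$.
\end{itemize}
The net is {\it Haag dual} if $\A(O^c)$ is generated by the algebras of the bounded double cones of $\MM$ which are spacelike to $O$. We need this only in Corollary \ref{dhr}.

A {\it representation} $\pi$ of $\A$ is a family of normal unital representations $\pi_X$ of $\A(X)$ on a separable Hilbert space $\H_\pi$, such that $\pi_Y$ extends $\pi_X$ if $X\subset Y$. We omit the subscript when possible. As on the circle, $\pi(\A(X))$ and $\pi(\A(X^c))$ commute. We say that $\pi$ is {\it covariant with positive energy} if there is a continuous unitary representation $U_\pi$ of $G$ on $\H_\pi$, whose translations have spectrum in $\overline V_+$, such that
\begin{equation}
\Ad U_\pi(g)\circ\pi_X=\pi_{gX}\circ\Ad U(g),\qquad g\in G,\ X\in\K.
\end{equation}
We write $\pi(\A)''=\bigvee_O\pi(\A(O))$ and $\pi(\A)'$ for its commutant. As in \cite{DHR}, $\pi$ is called {\it irreducible} if $\pi(\A)'$ is trivial. We call $U_\pi$ {\it inner} if $U_\pi(G)\subset\pi(\A)''$, which is automatic for irreducible $\pi$. If $U_\pi$ is inner, then $\pi(\A)''$ contains all the algebras $\pi(\A(X))$, so the projections of $\pi(\A)'$ define covariant subrepresentations.

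The {\it statistical dimension} of a covariant representation is given by the minimal index \cite{Kos,Lon89},
\begin{equation}
d(\pi)=[\pi(\A(X^c))':\pi(\A(X))]^{\frac12},
\end{equation}
which does not depend on $X$.

Let $\omega_X$ be the vacuum state, transported to $\pi(\A(X))$. Its modular group is $\Ad U_\pi(\Lambda_X(t))$. Define a positive operator $\delta_X$ by $\delta_X^{it}=U_\pi(\Lambda_X(-t))$. By Connes' spatial theory \cite{Con}, see also \cite[Section IX.3]{Tak}, there is a unique faithful normal semifinite weight $\psi_X$ on $\pi(\A(X))'$ with spatial derivative $d\psi_X/d\omega_X=\delta_X$. Its modular group is $\Ad\delta_X^{it}$. If $V:\H\to\H_\pi$ is bounded and $Vx=\pi(x)V$ for all $x\in\A(X)$, then
\begin{equation}
\label{weight}
\psi_X(VV^*)=\|\delta_X^{1/2}V\Omega\|^2,
\end{equation}
where the right side is infinite if $V\Omega$ is not in the domain of $\delta_X^{1/2}$. Since $\A(X)$ is a type III factor, there is a unitary such $V$. Hence every positive element of $\pi(\A(X))'$ is of the form $VV^*$.

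The following fact is a variant of a formula in \cite{Lon97}. We give the short proof.

\begin{proposition}
\label{bounded}
If $\psi_X(1)<\infty$ for some $X\in\K$, then $d(\pi)\leq\psi_X(1)$.
\end{proposition}

\begin{proof}
By covariance, $c=\psi_X(1)$ does not depend on $X$. Put $R=\pi(\A(X))$ and $S=\pi(\A(X^c))'$. Since $\delta_{X^c}=\delta_X^{-1}$, the modular group of the bounded weight $\psi_{X^c}$ on $S$ leaves $R$ invariant and restricts to the modular group of $\omega_X$. By Takesaki's theorem, and because $R$ is a factor, $\psi_{X^c}=c\,\omega_X\circ E$ for a faithful normal conditional expectation $E:S\to R$. Kosaki's operator valued weight $E^{-1}:R'\to S'$ is determined by
$$
\frac{d\omega_X}{d(\omega_{X^c}\circ E^{-1})}=\frac{d(\omega_X\circ E)}{d\omega_{X^c}}=c^{-1}\delta_X^{-1}.
$$
So $\omega_{X^c}\circ E^{-1}=c\,\psi_X$, and the index of $E$ is $E^{-1}(1)=c^2$.
\end{proof}

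\section{Cutting light cones}

In this section we work in the vacuum representation. For $a\in\RR^n$ put
$$
M_a=\A(V_-+a),\qquad N_a=M_a',\qquad N=N_0,\qquad H=e_0\cdot P.
$$
Then $N_b\subset N_a$ if $b-a\in\overline V_+$. Let $\Delta$ be the modular operator of $(N,\Omega)$, so that $\Delta^{it}$ implements the dilation by $e^{-2\pi t}$.

Call a self-adjoint operator $Q$ {\it admissible} if $Q\Omega=0$ and $\Delta^{it}Q\Delta^{-it}=e^{-2\pi t}Q$. For such $Q$ put $N_Q=e^{iQ}Ne^{-iQ}$. For example, $a\cdot P$ is admissible and $N_{a\cdot P}=N_a$. The modular operator $\Delta_Q$ of $(N_Q,\Omega)$ satisfies
\begin{equation}
\label{cocycle}
\Delta^{-it}\Delta_Q^{it}=e^{i(e^{2\pi t}-1)Q},
\end{equation}
so $Q$ is determined by $N_Q$. We shall use two theorems about a von Neumann algebra $R$ for which $\Omega$ is cyclic and separating, with modular operator $\Delta_R$.
\begin{itemize}
\item[(B)] \cite{Bor} If $Q\geq0$, $Q\Omega=0$ and $e^{isQ}Re^{-isQ}\subset R$ for $s\geq 0$, then $\Delta_R^{it}Q\Delta_R^{-it}=e^{-2\pi t}Q$.
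\item[(W)] \cite{Wie,AZ} If $R\subset N$ and $\Delta^{-it}R\Delta^{it}\subset R$ for $t\geq0$, then $R=N_Q$ for an admissible $Q\geq 0$, and $e^{isQ}Ne^{-isQ}\subset N$ for $s\geq0$.
\end{itemize}

Let $\BB=\{p\in\overline V_+\,|\,e_0\cdot p=1\}$. Writing $p=(1,w)$, we identify it with the closed unit ball of $\RR^{n-1}$. Let $\P$ be the vector lattice of functions on $\BB$ generated by the functions $p\mapsto a\cdot p$, $a\in\RR^n$. It contains the constants, and it is uniformly dense in $C(\BB)$ by the Stone--Weierstrass theorem.

\begin{proposition}
\label{lattice}
There is a linear map $F\mapsto P[F]$ from $\P$ into a space of strongly commuting self-adjoint operators, such that the following hold, with $M_F=e^{iP[F]}M_0e^{-iP[F]}$.
\begin{itemize}
\item[(a)] If $F(p)=a\cdot p$, then $P[F]=a\cdot P$, and hence $M_F=M_a$.
\item[(b)] If $F\leq F'$, then $P[F'-F]\geq0$ and $M_F\subset M_{F'}$.
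\item[(c)] $U(r)P[F]U(r)^*=P[F\circ r^{-1}]$ for every spatial rotation $r$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\L$ be the family of algebras obtained from the $N_a$, $a\in\overline V_+$, by finitely many joins and intersections. Each $R\in\L$ satisfies $N_{ce_0}\subset R\subset N$ for some $c>0$. Moreover $\Delta^{-it}R\Delta^{it}\subset R$ for $t\geq 0$, since this is true for each $N_a$. By (W), $R=N_{Q_R}$ for a unique admissible $Q_R\geq0$.

We first show that the $Q_R$ commute. Suppose that $Q\geq 0$, that $Q\Omega=0$, and that $\Ad e^{isQ}$ maps each $N_a$, $a\in\overline V_+$, into itself for $s\geq0$. Then it maps each $R\in\L$ into itself. By (B), applied to $N$ and to $R$, the operator $Q$ commutes with $\Delta^{-it}\Delta_R^{it}$, and so with $Q_R$ by Eq.~(\ref{cocycle}). This applies to $Q=b\cdot P$ with $b\in\overline V_+$. Hence $Q_{R'}$ commutes with all translations for every $R'\in\L$, and therefore
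$$
\Ad e^{isQ_{R'}}(N_a)=\Ad U(a)\big(\Ad e^{isQ_{R'}}(N)\big)\subset N_a,\qquad s\geq0.
$$
So the same argument applies to $Q=Q_{R'}$, and $Q_{R'}$ commutes with $Q_R$.

The algebra $N_{Q_R+Q_{R'}}=\Ad e^{iQ_{R'}}(R)$ is obtained from a lattice expression for $R$ by replacing each $N_a$ with $\Ad U(a)(R')\in\L$. Hence it is in $\L$. The family $\L$ is also dilation invariant. Thus the $Q_R$ form a convex cone, and their (closed) differences form a real vector space $\V$ of commuting admissible operators. It contains all the operators $a\cdot P$.

Order $\V$ by declaring $Q\preceq Q'$ if $N_Q\supset N_{Q'}$. Conjugating by $e^{iQ''}$ and by $\Delta^{it}$, we see that this order is compatible with sums and with positive multiples. The pair $Q_R,Q_{R'}$ has supremum $Q_{R\cap R'}$ and infimum $Q_{R\vee R'}$. Any pair in $\V$ takes this form after adding a common element, so $\V$ is a vector lattice, and $H$ is an order unit.

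Next, $0\preceq Q$ implies $Q\geq0$ as an operator. Indeed, we then have $Q\preceq sQ$ for $s\geq1$, so (W) applies to $N_Q$, and $N_Q$ determines $Q$. In particular, $0\preceq Q\preceq \varepsilon H$ for all $\varepsilon>0$ implies $Q=0$. Thus $\V$ is Archimedean.

By the Kakutani--Yosida theorem \cite[\S 45]{LZ}, the order of $\V$ is determined by the lattice homomorphisms $k:\V\to\RR$ with $k(H)=1$. For such a $k$, the linear functional $a\mapsto k(a\cdot P)$ is nonnegative on $\overline V_+$ and equals $1$ at $e_0$. Hence it is $a\mapsto a\cdot p_k$ for some $p_k\in\BB$. If $F\in\P$ is given by a lattice expression in functions $a_j\cdot p$, let $P[F]$ be the same expression in the $a_j\cdot P$, evaluated in $\V$. Then $k(P[F])=F(p_k)$ for all $k$. So $P[F]$ is well defined, linear and order preserving, which gives (a) and (b). Finally, $\Ad U(r)$ is an automorphism of the vector lattice $\V$, and (c) follows.
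\end{proof}

We now fix a group of Lorentz transformations. Let $b_j\in G$ be the boost of rapidity $\theta$ in the direction $e_j$, $j=1,\dots,n-1$, and let $\Gamma$ be the group they generate. The Lorentz group acts projectively on $\BB$. Let $\Sigma$ be the limit set of $\Gamma$, that is, the set of points of the sphere $\partial\BB$ in the closure of the $\Gamma$-orbit of the centre. The following lemma is classical. It is the only place where $n\geq3$ is essential.

\begin{lemma}
\label{group}
For sufficiently large $\theta$ the following hold.
\begin{itemize}
\item[(a)] $\Sigma$ has Lebesgue measure zero in $\partial\BB$.
\item[(b)] If $K\subset\BB\setminus\Sigma$ is compact, then $\inf\{\gamma e_0\cdot p\,|\,\gamma\in\Gamma,\ p\in K\}>0$.
\item[(c)] There is no $\Gamma$-invariant probability measure on the projective space of $\RR^n$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The caps $C(b_j^{\pm1})=\{w\in\BB\,|\,\pm w_j\geq\tanh(\theta/2)\}$ are disjoint for large $\theta$. Each $g=b_j^{\pm1}$ maps the complement of $C(g^{-1})$ into $C(g)$. Hence, for every $k$, $\Sigma$ is covered by the sets $g_1\cdots g_{k-1}(C(g_k)\cap\partial\BB)$, where $g_1\cdots g_k$ runs over the reduced words of length $k$. On the sphere, $g$ is conformal with factor $(\cosh\theta\pm w_j\sinh\theta)^{-1}$. For large $\theta$ this is at most $2/\cosh\theta$ on every cap other than $C(g^{-1})$. So the measure of $\Sigma$ is at most a constant times $\big((2n-2)(2/\cosh\theta)^{n-2}\big)^k$, which tends to zero if $\theta$ is large.

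(b) Suppose that $\gamma_ke_0\cdot p_k\to0$, with $p_k=(1,w_k)\in K$ and $w_k\to w$. Write $\gamma_ke_0=t_k(1,v_k)$, where $t_k\geq1$ and $|v_k|<1$. Then $\langle v_k,w_k\rangle\to1$. So $|w|=1$ and $v_k\to w$, that is, $w\in\Sigma$. This is a contradiction.

(c) By Poincar\'e recurrence, a probability measure invariant under $b_j$ is carried by the eigenlines of $b_j$. These are the lines through $e_0\pm e_j$ and the lines orthogonal to both $e_0$ and $e_j$. Since $n-1\geq2$, no line is an eigenline of all the $b_j$.
\end{proof}

From now on such a $\theta$ is fixed.

\begin{proposition}
\label{dense}
Every $x\in M_{e_0}$ is the strong limit of a bounded sequence $x_k$ such that, for suitable $s_k>0$,
$$
x_k\in M_{e_0}\cap\bigcap_{\gamma\in\Gamma}M_{s_k\gamma e_0}.
$$
\end{proposition}

\begin{proof}
Choose a faithful normal state $\varrho$ on ${\rm B}(\H)$ with $\varrho(H)<\infty$. By Proposition \ref{lattice}, $F\mapsto\varrho(P[F])$ is a positive linear functional on $\P$, so it is given by a finite measure $\mu$ on $\BB$. After averaging $\varrho$ over the rotations, we may assume that $\mu$ is rotation invariant. Its restriction to $\partial\BB$ is then a multiple of Lebesgue measure, and $\mu(\Sigma)=0$.

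Hence there are $F_k\in\P$, with $0\leq F_k\leq 1$, which vanish near $\Sigma$ and satisfy $\int(1-F_k)\,d\mu\to0$. To obtain them, take a continuous function with these properties, approximate it within $\varepsilon$ by some $F\in\P$, and use $\min(1,\max(0,F-\varepsilon))$.

By Lemma \ref{group}(b), there is $s_k>0$ such that $F_k(p)\leq s_k\,\gamma e_0\cdot p$ for all $p\in\BB$ and $\gamma\in\Gamma$. By Proposition \ref{lattice}, $M_{F_k}$ is contained in $M_{e_0}$ and in every $M_{s_k\gamma e_0}$.

Put $Q_k=P[1-F_k]\geq0$. Then
$$
\varrho(|e^{iQ_k}-1|^2)\leq2\varrho(Q_k)\to0,
$$
and since $\varrho$ is faithful, $e^{iQ_k}\to1$ strongly. The operators $x_k=e^{-iQ_k}xe^{iQ_k}$ belong to $M_{F_k}$ and converge strongly to $x$.
\end{proof}

\section{Conformal covariance and finite dimension}

Let $\pi$ be a covariant representation with positive energy, and assume that $U_\pi$ is inner. We put
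$$
\beta_g=\Ad U_\pi(g),\qquad B_a=\pi(M_a)',\qquad B=B_0,\qquad \C=\pi(\A)'.
$$
For $a\in\overline V_+$, the translation $\beta_a$ maps $B$ isomorphically onto $B_a\subset B$. The algebras $B_{te_0}$ decrease to $\C$ as $t\to\infty$, and every $\beta_g$ acts trivially on $\C$.

Let $\psi=\psi_{V_-}$ and $\delta=\delta_{V_-}$. Then $\psi$ is a weight on $B$, and its modular group is the group of dilations. By Eq.~(\ref{weight}), $\psi$ is invariant under the Lorentz transformations, because they preserve $V_-$ and commute with $\delta$.

The first lemma uses positivity of the energy, cf.\ \cite{BCL} for nets on the circle.

\begin{lemma}
\label{semifinite}
If $a\in\overline V_+$, $b\in B$ is positive and $\psi(b)<\infty$, then $\psi(\beta_a(b))=\psi(b)$. In particular, $\psi$ is semifinite on $B_a$.
\end{lemma}

\begin{proof}
Write $b=VV^*$ as in Eq.~(\ref{weight}), so that $\xi=V\Omega$ is in the domain of $\delta^{1/2}$. The operator $V_a=U_\pi(a)VU(a)^*$ intertwines the actions of $M_a\supset M_0$. It satisfies $V_aV_a^*=\beta_a(b)$ and $V_a\Omega=U_\pi(a)\xi$. For real $z$ we have
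$$
\delta^{iz}U_\pi(a)\xi=U_\pi(e^{-2\pi z}a)\,\delta^{iz}\xi.
$$
The generator of $s\mapsto U_\pi(sa)$ is positive. Hence the right side extends to a bounded continuous function on the strip $-\frac12\leq{\rm Im}\,z\leq0$, analytic in the interior. So $U_\pi(a)\xi$ is in the domain of $\delta^{1/2}$, and $\delta^{1/2}U_\pi(a)\xi=U_\pi(-a)\delta^{1/2}\xi$. Now apply Eq.~(\ref{weight}) to $V_a$.
\end{proof}

For $s>0$ define
\begin{equation}
\B_s=\bigvee_{\gamma\in\Gamma}B_{s\gamma e_0}\subset B.
\end{equation}
These algebras are $\Gamma$-invariant and decrease as $s$ grows. Since $\B_s\supset B_{se_0}$, the weight $\psi$ is semifinite on $\B_s$.

\begin{lemma}
\label{tail}
$\bigcap_{s>0}\B_s=\C$.
\end{lemma}

\begin{proof}
Let $b\in\bigcap_s\B_s$ and $x\in M_{e_0}$, and take $x_k$, $s_k$ as in Proposition \ref{dense}. Any two of the cones $V_-+a$ are contained in a third, so $\pi(x_k)$ does not depend on the cone used to define it. It therefore commutes with every $B_{s_k\gamma e_0}$, and hence with $b$. Since $\pi$ is normal on $M_{e_0}$, also $\pi(x)$ commutes with $b$.

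Thus $\bigcap_s\B_s\subset B_{e_0}$. The left side is dilation invariant, so it is contained in $\bigcap_{t>0}B_{te_0}=\C$. The opposite inclusion is clear.
\end{proof}

We shall use twice the following fact. If von Neumann algebras $R_s$ decrease to $R$ and $\varphi$ is a normal functional, then
\begin{equation}
\label{martingale}
\|\varphi|_{R_s}\|\to\|\varphi|_R\|.
\end{equation}
To see this, take a weak limit point of elements of the unit balls of the $R_s$ at which $\varphi$ attains its norm.

\begin{lemma}
\label{state}
There is a normal state $\chi$ on $B$ such that $\chi\circ\beta_a=\chi$ for all $a\in\overline V_+$.
\end{lemma}

\begin{proof}
Let $L^2(B,\psi)$ be the GNS space of $\psi$, and let $\eta(b)$ be the vector associated with $b$ when $\psi(b^*b)<\infty$. For $\gamma\in\Gamma$ and $a\in\overline V_+$ put
$$
\lambda(\gamma)\eta(b)=\eta(\beta_\gamma(b)),\qquad S_a\eta(b)=\eta(\beta_a(b)).
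$$
Then $\lambda$ is a unitary representation of $\Gamma$. By Lemma \ref{semifinite}, $S$ is a semigroup of isometries. It is weakly continuous, because $\eta$ is closed for the weak topologies, and hence it is strongly continuous. We have
$$
\lambda(\gamma)S_a\lambda(\gamma)^*=S_{\gamma a},\qquad S_ab=\beta_a(b)S_a\quad(b\in B).
$$
It suffices to find a unit vector $\zeta$ fixed by all the $S_a$. Indeed, in that case
$$
(\zeta,\beta_a(b)\zeta)=(S_a\zeta,\beta_a(b)S_a\zeta)=(S_a\zeta,S_ab\zeta)=(\zeta,b\zeta).
$$

We first construct almost $\Gamma$-invariant vectors. Fix a normal state $\varphi$ on $B$. For $\gamma\in\Gamma$, the functional $\varphi\circ\beta_\gamma^{-1}-\varphi$ vanishes on $\C$. By Lemma \ref{tail} and Eq.~(\ref{martingale}), its norm on $\B_s$ tends to zero as $s\to\infty$.

Since $\psi$ is semifinite on $\B_s$, the GNS space $L^2(\B_s,\psi)$ is a standard form of $\B_s$. It is a $\lambda$-invariant subspace of $L^2(B,\psi)$. Since $\beta_\gamma$ preserves $\psi$, the restriction of $\lambda(\gamma)$ to this subspace is the canonical implementation of $\beta_\gamma|_{\B_s}$. Let $\xi_s$ be the unit vector which represents $\varphi|_{\B_s}$ in the natural cone of $L^2(\B_s,\psi)$. The Powers--St\o rmer inequality \cite[Section IX.1]{Tak} gives
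\begin{equation}
\label{almost}
\|\lambda(\gamma)\xi_s-\xi_s\|^2\leq\|(\varphi\circ\beta_\gamma^{-1}-\varphi)|_{\B_s}\|\longrightarrow0,\qquad\gamma\in\Gamma.
\end{equation}

For $\xi\in L^2(B,\psi)$, the formula $a-a'\mapsto(S_{a'}\xi,S_a\xi)$, with $a,a'\in\overline V_+$, gives a well defined continuous function of positive type on $\RR^n$. By Bochner's theorem there is a measure $\mu_\xi$ on $\RR^n$, of mass $\|\xi\|^2$, such that
$$
(\xi,S_a\xi)=\int e^{ia\cdot p}\,d\mu_\xi(p).
$$
We have $\mu_{\lambda(\gamma)\xi}=\gamma_*\mu_\xi$. For each Borel set $E$, the map $\xi\mapsto\mu_\xi(E)$ is a positive quadratic form bounded by $\|\xi\|^2$. Hence $|\mu_\xi(E)-\mu_{\xi'}(E)|\leq2\|\xi-\xi'\|$ for unit vectors $\xi$ and $\xi'$.

Suppose that $\mu_{\xi_s}(\{0\})=0$ for all $s$. Then each $\mu_{\xi_s}$ projects to a probability measure on the projective space of $\RR^n$. By Eq.~(\ref{almost}), any weak limit point of these measures as $s\to\infty$ is $\Gamma$-invariant. This contradicts Lemma \ref{group}(c).

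So $\mu_\xi(\{0\})>0$ for some $\xi$. Fix a cube $D\subset V_+$, and let $\zeta$ be a weak limit point, as $T\to\infty$, of the averages of $S_a\xi$ over $a\in TD$. Then $\zeta$ is fixed by all the $S_a$, and $(\xi,\zeta)=\mu_\xi(\{0\})\neq0$.
\end{proof}

\begin{lemma}
\label{finite}
There is a nonzero projection $f\in\C$ with $\psi(f)<\infty$.
\end{lemma}

\begin{proof}
Let $\chi$ be as in Lemma \ref{state}, and let $e\in B$ be its support. For $t\geq0$ we have $\chi(\beta_{te_0}(e))=1$, and so $\beta_{te_0}(e)\geq e$. This means that $(1-e)U_\pi(-te_0)e=0$ for $t\geq0$. By positivity of the energy and analytic continuation, the same holds for all real $t$. Hence $e=\beta_{te_0}(e)\in B_{te_0}$ for all $t$, that is, $e\in\C$.

By Eq.~(\ref{weight}), the weight of the subrepresentation defined by $e$ is the restriction of $\psi$ to $eBe$. We may therefore assume that $\chi$ is faithful.

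If $\chi'$ is another translation invariant normal state on $B$, then by Eq.~(\ref{martingale})
$$
\|\chi-\chi'\|=\|(\chi-\chi')|_{B_{te_0}}\|\longrightarrow\|(\chi-\chi')|_\C\|.
$$
The composition of $\chi$ with a dilation is again translation invariant, and it agrees with $\chi$ on $\C$. So it equals $\chi$. In other words, $\chi$ is invariant under the modular group of $\psi$. By the theorem of Pedersen and Takesaki \cite{PT}, $\chi=\psi(h\,\cdot\,)$ for a positive operator $h\neq0$ affiliated with the centralizer of $\psi$.

Let $b$ be in this centralizer, that is, let $b\in B$ be fixed by the dilations. Since $\chi$ is dilation invariant, the number
$$
\chi\big((\beta_{te_0}(b)-b)^*(\beta_{te_0}(b)-b)\big)
$$
does not depend on $t>0$. It tends to zero as $t\to0$. So $b=\beta_{te_0}(b)$ for all $t>0$, and $b\in\C$.

Thus $h$ is affiliated with $\C$. For small $\varepsilon>0$, its spectral projection $f$ for the interval $[\varepsilon,\infty)$ is nonzero, and $\psi(f)\leq\varepsilon^{-1}\chi(f)<\infty$.
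\end{proof}

We can now prove the main result.

\begin{theorem}
\label{main}
Let $\A$ be a conformal net in $n\geq3$ space-time dimensions. Every irreducible covariant representation of $\A$ with positive energy has finite statistical dimension. More generally, every covariant representation $\pi$ with positive energy for which $U_\pi$ is inner is a direct sum of irreducible representations with finite statistical dimension.
\end{theorem}

\begin{proof}
Take $f$ as in Lemma \ref{finite}. By Proposition \ref{bounded}, the subrepresentation defined by $f$ has finite dimension. If $\pi$ is irreducible, then $f=1$ and we are done.

In general, $f\C f$ is contained in the relative commutant of a subfactor with finite index, so it is finite dimensional. A minimal projection $f_0\in f\C f$ defines an irreducible subrepresentation, which has finite dimension because $\psi(f_0)<\infty$. The same argument applies to every nonzero subrepresentation of $\pi$, and Zorn's lemma gives the decomposition.
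\end{proof}

\begin{corollary}
\label{dhr}
Let $\A$ be a Haag dual conformal net.
\begin{itemize}
\item[(a)] Every irreducible covariant representation with positive energy is a DHR sector with finite statistics. In particular it has a conjugate.
\item[(b)] If $n=4$, every covariant representation with positive energy is a direct sum of such sectors. Hence it is contained in a multiple of the representation of $\A$ on the Hilbert space of the Doplicher--Roberts field net.
\end{itemize}
\end{corollary}

\begin{proof}
(a) The selection criterion of \cite{DHR} holds because $\A(O^c)$ is a type III factor. Let $\rho$ be an equivalent endomorphism localized in $O$. Then $\rho(\A(O))\subset\A(O)$ has index $d(\pi)^2<\infty$, and so the dimension of $\rho^k(\A(O))'\cap\A(O)$ is at most $d(\pi)^{2k}$. If $\rho$ had infinite statistics, the statistics operators would give a faithful copy of the group algebra of the $k$-th symmetric group in this relative commutant \cite{DHR}. Then $k!\leq d(\pi)^{2k}$ for all $k$, which is impossible.

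(b) For $q\in\widetilde\MM$, let $\R_q$ be generated by the algebras $\pi(\A(Y))$ with $\overline Y$ spacelike to $q$. Thus $\R_{i^0}=\pi(\A)''$. By Haag duality and covariance, $\pi(\A(X))\subset\R_q$ whenever $q\in X$.

Let $q'$ be spacelike to $q$, and let $\overline Y$ be spacelike to $q'$. Then $Y\cup\{q\}\subset Z^c$ for a small double cone $Z$ around $q'$. Hence $\R_{q'}\subset\R_q$, and by symmetry the two algebras are equal. Any two points are joined by a finite chain of successively spacelike points. So $\R_q$ does not depend on $q$. It follows that $\pi(\A)''$ is invariant under $\Ad U_\pi(G)$ and contains all the algebras $\pi(\A(X))$.

By K\"oster's theorem \cite{Koe}, a positive energy representation of the conformal group which acts by automorphisms on a von Neumann algebra can be replaced by an inner one, with positive energy, inducing the same automorphisms. So Theorem \ref{main} applies. The last statement follows from the completeness of the field net \cite{DR}.
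\end{proof}

\begin{remark}
{\rm The sectors of \cite{Car03} arise as irreducible restrictions to a conformal subsystem $\A_1\subset\A$ with infinite index, through the formula $d(\pi|_{\A_1})=[\A:\A_1]\,d(\pi)$. The proof of this formula in \cite[Section 3]{Car03} is valid in every dimension. Theorem \ref{main} therefore shows that the construction has no analogue for $n\geq3$: if $[\A:\A_1]=\infty$, no covariant representation of $\A$ with positive energy restricts to an irreducible representation of $\A_1$.}
\end{remark}

\begin{remark}
{\rm The same sectors show that Theorem \ref{main} is false on the circle. On the circle and in two dimensions the connected stabilizer of a light cone is abelian, and no subgroup of it has the property in Lemma \ref{group}(c).}
\end{remark}

\end{document}
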